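\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sha}{\operatorname{Sha}}

\title[Minimal models of diffeomorphic threefolds]{On the number of minimal models of diffeomorphic threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct diffeomorphic smooth projective threefolds of Kodaira dimension one with an unbounded number of minimal models, so that a conjecture of Cascini and Lazi\'c, known for threefolds of general type, fails for arbitrary threefolds.
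\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective variety. A \emph{minimal model} of $X$ is a projective variety which is birational to $X$ and has $\Q$-factorial terminal singularities and nef canonical divisor. We write $\mu(X)$ for the number of isomorphism classes of minimal models of $X$.

A surface has at most one minimal model, but a threefold may have many. The number $\mu(X)$ is finite for threefolds of general type by Kawamata and Matsuki \cite{KaMa87}, and for all threefolds of positive Kodaira dimension by Kawamata \cite{Kaw97}. Cascini and Lazi\'c bounded the number of log terminal models of certain three-dimensional pairs in terms of their topology. In the introduction of \cite{CL14} they conjectured that the number of minimal models of a smooth projective threefold is governed by its topology alone. The weakest form of this prediction reads as follows.

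\begin{conjecture}\label{conj}
If $X$ is a smooth projective threefold, then $\mu(X)$ is bounded by a constant which depends only on the topological space underlying $X$.
\end{conjecture}

Martinelli, Schreieder and Tasin \cite[Corollary 3]{MST20} stated the conjecture for threefolds of general type and proved it in that case, with a bound in terms of the Betti numbers. See also \cite{BCT25} for a recent account.

\medskip

We show that Conjecture \ref{conj} is false, even for small deformations of a single threefold.

\begin{theorem}\label{main}
There exists a proper holomorphic submersion $\mathcal X\to \C$, whose fibres $\mathcal X_s$ are simply connected threefolds, such that:
\begin{enumerate}
\item for every $s\in\Q$, the threefold $\mathcal X_s$ is projective, its canonical divisor is nef and its Kodaira dimension is one;
\item $\mu(\mathcal X_0)=1$;
\item for every integer $m\ge 3$,
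$$
\mu(\mathcal X_{1/m})=\frac{m^3}{6}\prod_{p\mid m}\Big(1-\frac1{p^2}\Big),
$$
where $p$ runs over the prime divisors of $m$.
\end{enumerate}
\end{theorem}

By Ehresmann's theorem the threefolds $\mathcal X_{1/m}$ are all diffeomorphic, and the number in (3) is larger than $m^3/\pi^2$. Hence the assumption of general type cannot be removed from the theorem of \cite{MST20}. Examples in every higher dimension are given in Remark \ref{higher}.

The threefold $\mathcal X_0$ is a small resolution of the fibre product of an elliptic K3 surface with itself, and the other fibres are obtained by twisting the two factors in the sense of Kodaira \cite{Kod63}. Small resolutions of fibre products of rational elliptic surfaces were introduced by Schoen \cite{Sch88}, and the birational geometry of such fibre products was studied in \cite{Nam91}. The chambers that we meet are those of the Voronoi decomposition of the cone of binary quadratic forms, which is familiar from degenerations of abelian surfaces (e.g.\ see \cite{Nam80}). Our point is that twisting changes neither the topology nor the chambers, while it cuts the group which identifies different chambers down from $\GL(2,\Z)$ to a congruence subgroup.

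\section{Preliminary results}

Let $B=\mathbb P^1$ and let $K=\C(B)$. We fix binary forms $a_8$ and $a_{12}$, of degrees $8$ and $12$, such that $4a_8^3+27a_{12}^2$ has $24$ distinct zeros and no non-trivial automorphism of $B$ preserves the set of zeros of $a_8$. A general choice has both properties. The Weierstrass equation $y^2=x^3+a_8x+a_{12}$ defines an elliptic K3 surface
$$\pi\colon S\to B$$
with a zero section, inside a $\mathbb P^2$-bundle $P\to B$. We have $\omega_{S/B}\simeq\pi^*\mathcal O_B(2)$, and the singular fibres are $24$ irreducible nodal cubics. The function $j\colon B\to \mathbb P^1$ is not constant and vanishes exactly at the zeros of $a_8$. In particular, the generic fibre $E$ of $\pi$ satisfies $\operatorname{End}(E_{\overline K})=\Z$.

The smooth locus of $\pi$ is a commutative group over $B$. Let $\mathcal S$ be the sheaf of its holomorphic sections, let $\mathcal L$ be its Lie algebra, which is a line bundle on $B$, and let $\exp\colon\mathcal L\to\mathcal S$ be the exponential map. A section of $\mathcal S$ over an open set $U$ acts on $\pi^{-1}(U)$ by translation. Thus a class $\tau\in H^1(B,\mathcal S)$ defines an elliptic surface $S_\tau\to B$, obtained by gluing pieces of $S$ along a cocycle which represents $\tau$. We denote by $\Sha$ the torsion subgroup of $H^1(B,\mathcal S)$.

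The next statement is due to Kodaira, Ogg and Shafarevich (see \cite[\S\S 10--11]{Kod63}, \cite[\S 1.5]{FM94} and \cite[Chapter 11, \S 5]{Huy16}).

\begin{theorem}\label{kodaira}
With the notation above:
\begin{enumerate}
\item The kernel $\Lambda$ of $\exp\colon H^1(B,\mathcal L)\to H^1(B,\mathcal S)$ is isomorphic to the image of $H^2(S,\Z)$ in $H^2(S,\mathcal O_S)$. In particular, it is a free abelian group of rank $22-\rho(S)\ge 2$.
\item If $\tau\in\Sha$, then $S_\tau$ is projective and its generic fibre $T_\tau$ is a torsor under $E$. The map $\tau\mapsto[T_\tau]$ is an injective homomorphism $\Sha\to H^1(K,E)$.
\end{enumerate}
\end{theorem}

Let $Y=S\times_BS$ and, from now on, let $X$ be the blow-up of $Y$ along the diagonal. We denote by $f\colon X\to B$ the induced fibration and by $p_1,p_2\colon X\to S$ the two projections. The group law defines a rational map $p_3=-p_1-p_2$ from $X$ to $S$.

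\begin{lemma}\label{untwisted}
The threefold $X$ is smooth and simply connected, all the fibres of $f$ are irreducible, and $\omega_{X/B}\simeq f^*\mathcal O_B(4)$. Moreover:
\begin{enumerate}
\item $p_3$ is a morphism and $(p_1,p_2,p_3)\colon X\to S\times_BS\times_BS$ is finite;
\item every singular fibre of $f$ contains curves $C_1,C_2,C_3$ such that $p_i$ contracts $C_k$ if and only if $i\neq k$.
\end{enumerate}
\end{lemma}

\begin{proof}
The singular points of $Y$ are the points $(n,n)$, where $n$ is the node of a singular fibre $S_b$. In suitable analytic coordinates at $n$ we have $\pi=xy$, so that $Y$ is given by $x_1y_1=x_2y_2$, that is, by
$$(x_1-x_2)\,y_1=x_2\,(y_2-y_1).$$
The diagonal is the plane $x_1-x_2=y_2-y_1=0$. Hence $X\to Y$ is a small resolution of $24$ ordinary double points. The fibres of $Y\to B$ are irreducible and $\omega_{Y/B}$ is the pull-back of $\mathcal O_B(4)$. Since no divisor is contracted, the same holds on $X$.

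Let $U\subset B$ be the set of regular values of $\pi$. The group $\pi_1(f^{-1}(U))$ surjects onto $\pi_1(X)$, and it is generated by loops in the zero section and loops in the two factors of a smooth fibre. Each of these loops lies in one of the surfaces $S\times_B0$ and $0\times_BS$. These surfaces avoid the singular points of $Y$ and they are simply connected, being isomorphic to $S$. Thus $\pi_1(X)=1$.

The threefold $X$ is a subvariety of the blow-up of $P\times_BP$ along its diagonal. Therefore every $\xi\in X$ determines a line $\ell(\xi)$ in the plane $P_{f(\xi)}$, which passes through $p_1(\xi)$ and $p_2(\xi)$, and $\xi\mapsto\ell(\xi)$ is a morphism. No fibre of $\pi$ contains a line, so
$$I=\{(\xi,z)\in X\times_BS \mid z\in\ell(\xi)\}$$
is finite and flat of degree three over $X$. The closure of the graph of $p_3$ is contained in $I$. It is therefore finite and birational over the smooth variety $X$, and so $p_3$ is a morphism. The equality of zero-cycles
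\begin{equation}\label{collinear}
\ell(\xi)\cdot S_{f(\xi)}=[p_1(\xi)]+[p_2(\xi)]+[p_3(\xi)]
\end{equation}
holds on $f^{-1}(U)$ and, by continuity, it holds on $X$.

Let $S_b$ be a singular fibre with node $n$. Let $C_1$ and $C_2$ be the strict transforms of $S_b\times\{n\}$ and $\{n\}\times S_b$, and let $C_3$ be the exceptional curve over $(n,n)$. As $\xi$ moves along any of these curves, $\ell(\xi)$ runs through the lines containing $n$. A general such line cuts out $2[n]+[z]$ on $S_b$, where $z$ is a general point of $S_b$. Now \eqref{collinear} gives (2). In particular, $p_3$ contracts none of the exceptional curves of $X\to Y$, which completes the proof of (1).
\end{proof}

We will also need a standard criterion for two minimal models to be isomorphic.

\begin{lemma}\label{criterion}
Let $V_1$ be a smooth projective threefold and let $h\colon V_1\to B$ be a fibration such that $K_{V_1}$ is the pull-back of an ample divisor. Let $\varphi\colon V_1\dashrightarrow V_2$ be a birational map to a minimal model.

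Then $\varphi$ is an isomorphism in codimension one. If the strict transform of some ample divisor on $V_2$ is $h$-nef, then $\varphi$ is an isomorphism.
\end{lemma}

\begin{proof}
The first claim holds for any birational map between minimal models \cite[Theorem 3.52]{KM98}. Let $r_i\colon W\to V_i$ resolve $\varphi$, so that $r_1$ and $r_2$ have the same exceptional divisors. Let $N_2$ be a nef divisor on $V_2$, with strict transform $N_1$, and assume that $r_1^*N_1$ is $r_2$-nef. The exceptional divisor $G=r_1^*N_1-r_2^*N_2$ is $r_2$-nef and $-G$ is $r_1$-nef, so $G=0$ by the negativity lemma \cite[Lemma 3.39]{KM98}.

We first take $N_2=K_{V_2}$. It follows that every curve contracted by $r_2$ is contracted by $h\circ r_1$. We may therefore take for $N_2$ the given ample divisor, and we find that every curve contracted by $r_1$ is contracted by $r_2$. Thus $\varphi$ is a small birational morphism. Since $V_2$ is $\Q$-factorial, $\varphi$ is an isomorphism.
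\end{proof}

\section{Proofs}

By Lemma \ref{untwisted}, the threefold $X$ is the normalisation of the closure of $\{z_1+z_2+z_3=0\}$ in $S\times_BS\times_BS$. If $t_1,t_2$ are local sections of $\mathcal S$, then the translation by $(t_1,t_2,-t_1-t_2)$ preserves this closure. In this way $\mathcal S\oplus\mathcal S$ acts on $X$ over $B$.

Given $\alpha=(\alpha_1,\alpha_2)\in H^1(B,\mathcal S)^2$, we use this action to glue pieces of $X$ along a cocycle which represents $\alpha$. The result is a compact complex manifold with a map
$$f_\alpha\colon X_\alpha\to B$$
which is isomorphic to $f$ locally over $B$. Let $\alpha_3=-\alpha_1-\alpha_2$. The morphisms $p_i$ glue to holomorphic maps $X_\alpha\to S_{\alpha_i}$, which we still call $p_i$.

\begin{lemma}\label{projective}
If $\alpha\in\Sha^2$, then $X_\alpha$ is projective and $\omega_{X_\alpha}\simeq f_\alpha^*\mathcal O_B(2)$. The generic fibre of $f_\alpha$ is the torsor $T_{\alpha_1}\times T_{\alpha_2}$ under $E\times E$.
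\end{lemma}

\begin{proof}
The map $X_\alpha\to S_{\alpha_1}\times S_{\alpha_2}\times S_{\alpha_3}$ is finite by Lemma \ref{untwisted}, and its target is projective by Theorem \ref{kodaira}. Thus $X_\alpha$ is projective and the maps $p_i$ are algebraic. The morphism $X_\alpha\to S_{\alpha_1}\times_BS_{\alpha_2}$ is an isomorphism over the regular values of $\pi$, which identifies the generic fibre.

Translations act trivially on the holomorphic two-forms of an abelian surface. Hence the isomorphism $\omega_{X/B}\simeq f^*\mathcal O_B(4)$ is compatible with the gluing, and $\omega_{X_\alpha}\simeq f_\alpha^*(\mathcal O_B(4)\otimes\omega_B)$.
\end{proof}

Let $\alpha\in\Sha^2$. The geometric generic fibre of $f_\alpha$ is identified, up to a translation, with $A=E_{\overline K}\times E_{\overline K}$. If $D$ is a $\Q$-divisor on $X_\alpha$ and $(u,v)\in\Z^2$, we define $q_D(u,v)$ to be the degree of the pull-back of $D$ by
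$$E_{\overline K}\to A,\qquad z\mapsto(uz,vz).$$
This number depends linearly on the class of $D$ in $\operatorname{NS}(A)_\Q$. Consider the linear forms
$$\lambda_1=u,\qquad\lambda_2=v,\qquad\lambda_3=-u-v$$
and the cone of quadratic forms
$$\mathcal C=\{c_1\lambda_1^2+c_2\lambda_2^2+c_3\lambda_3^2\mid c_1,c_2,c_3\in\Q_{\ge0}\}.$$

\begin{lemma}\label{nef}
Let $\alpha\in\Sha^2$. The functions $q_D$ are exactly the binary quadratic forms with rational coefficients, and a $\Q$-divisor $D$ on $X_\alpha$ is $f_\alpha$-nef if and only if $q_D\in\mathcal C$.
\end{lemma}

\begin{proof}
Let $D_i$ be the pull-back by $p_i$ of an ample $\Q$-divisor on $S_{\alpha_i}$ of degree one on the fibres. Multiplication by $k$ on an elliptic curve has degree $k^2$, so $q_{D_i}=\lambda_i^2$. These three forms are a basis of the space of binary quadratic forms. Since $\operatorname{End}(E_{\overline K})=\Z$, the group $\operatorname{NS}(A)$ has rank three. Hence the classes of $D_1,D_2,D_3$ are a basis of $\operatorname{NS}(A)_\Q$, and the first claim follows.

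Write $q_D=\sum c_i\lambda_i^2$. Then $G=D-\sum c_iD_i$ is numerically trivial on $A$. If $H$ is ample on $X_\alpha$ and $F$ is any fibre of $f_\alpha$, we get
$$G^2\cdot F=G\cdot H\cdot F=0.$$
As $F$ is irreducible, the Hodge index theorem on a resolution of $F$ shows that $G$ has degree zero on every curve in $F$. Thus $D$ is numerically equivalent to $\sum c_iD_i$ over $B$.

The divisors $D_i$ are nef, so $D$ is $f_\alpha$-nef if all the $c_i$ are non-negative. Conversely, the curves of Lemma \ref{untwisted} satisfy $D\cdot C_i=c_i\,D_i\cdot C_i$ and $D_i\cdot C_i>0$.
\end{proof}

The group $\GL(2,\Z)$ acts by matrix multiplication on $\Z^2$, on $E\times E$ and on $\Sha^2$.

\begin{lemma}\label{birational}
Let $\alpha,\beta\in\Sha^2$. Every birational map $\varphi\colon X_\alpha\dashrightarrow X_\beta$ commutes with the fibrations to $B$, and there exists $g\in\GL(2,\Z)$ such that $\beta=g\alpha$ and
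\begin{equation}\label{transform}
q_{\varphi^*D}=q_D\circ g\qquad\text{for every $\Q$-divisor $D$ on $X_\beta$}.
\end{equation}
Conversely, for every $g\in\GL(2,\Z)$ there exists a birational map $X_\alpha\dashrightarrow X_{g\alpha}$ which satisfies \eqref{transform}.
\end{lemma}

\begin{proof}
By Lemma \ref{projective}, the maps $f_\alpha$ and $f_\beta$ are the Iitaka fibrations. Thus $f_\beta\circ\varphi=\sigma\circ f_\alpha$ for some automorphism $\sigma$ of $B$. For a very general $b\in B$, the abelian surfaces $S_b\times S_b$ and $S_{\sigma(b)}\times S_{\sigma(b)}$ are birational, hence isomorphic, and $\operatorname{End}(S_b)=\Z$. Every elliptic curve through the origin of $S_b\times S_b$ is then the image of $z\mapsto(uz,vz)$ for some coprime integers $u,v$, and so it is isomorphic to $S_b$. It follows that $j\circ\sigma=j$. In particular $\sigma$ preserves the zeros of $a_8$, and therefore $\sigma$ is the identity.

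Thus $\varphi$ is a birational map $T_{\alpha_1}\times T_{\alpha_2}\dashrightarrow T_{\beta_1}\times T_{\beta_2}$ over $K$. A birational map between torsors under an abelian variety is an isomorphism, and it is equivariant with respect to a group automorphism $g$ of the abelian variety. In our case $g\in\operatorname{Aut}(E\times E)=\GL(2,\Z)$. For a given $g$, a $g$-equivariant isomorphism exists if and only if $g$ maps the class of the first torsor in $H^1(K,E)^2$ to the class of the second. By Theorem \ref{kodaira}, this means that $\beta=g\alpha$. Finally, over $\overline K$ such an isomorphism is the composition of $g$ and a translation, which gives \eqref{transform}.
\end{proof}

Let $\Gamma\subset\GL(2,\Z)$ be the stabiliser of $\mathcal C$. An element of $\Gamma$ permutes the three extremal rays of $\mathcal C$, and hence the six primitive forms $\pm\lambda_i$. Since $\lambda_1+\lambda_2+\lambda_3=0$, it acts on $\lambda_1,\lambda_2,\lambda_3$ as a permutation followed by a common sign, and all these substitutions occur. Thus $\Gamma$ has order $12$, and its matrices have entries in $\{0,\pm1\}$.

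\begin{proposition}\label{count}
Let $\alpha\in\Sha^2$. Then $\beta\mapsto X_\beta$ induces a bijection from the set of $\Gamma$-orbits in $\GL(2,\Z)\cdot\alpha$ to the set of isomorphism classes of minimal models of $X_\alpha$.
\end{proposition}

\begin{proof}
By Lemmas \ref{projective} and \ref{birational}, each $X_{g\alpha}$ is a minimal model of $X_\alpha$.

Let $V$ be any minimal model of $X_\alpha$ and let $H$ be the strict transform on $X_\alpha$ of an ample divisor on $V$. Then $H$ is big, so its restriction to the abelian surface $A$ is big, hence ample. Thus the rational form $q_H$ is positive on $\Z^2\setminus\{0\}$, and it is positive definite. By Gauss reduction, there exists $g\in\GL(2,\Z)$ such that
$$q_H\circ g^{-1}=au^2+2buv+cv^2\qquad\text{with }0\le 2b\le a\le c.$$
This form is equal to $(a-b)\lambda_1^2+(c-b)\lambda_2^2+b\lambda_3^2$, so it belongs to $\mathcal C$. By Lemma \ref{birational}, it is the form associated to the strict transform of $H$ under a birational map $X_\alpha\dashrightarrow X_{g\alpha}$. Lemma \ref{nef} shows that this strict transform is nef over $B$, and Lemma \ref{criterion} gives $V\simeq X_{g\alpha}$.

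It remains to show that, for $\beta,\beta'\in\Sha^2$, the threefolds $X_\beta$ and $X_{\beta'}$ are isomorphic if and only if $\beta'\in\Gamma\cdot\beta$. Let $\varphi\colon X_\beta\to X_{\beta'}$ be an isomorphism and let $g$ be as in Lemma \ref{birational}, so that $\beta'=g\beta$. A divisor $D$ is nef over $B$ if and only if $\varphi^*D$ is. By Lemma \ref{nef} and \eqref{transform}, we get $g\in\Gamma$.

Conversely, let $g\in\Gamma$ and let $\varphi\colon X_\beta\dashrightarrow X_{g\beta}$ satisfy \eqref{transform}. If $D$ is ample on $X_{g\beta}$, then $q_{\varphi^*D}\in\mathcal C$. Thus $\varphi^*D$ is nef over $B$, and $\varphi$ is an isomorphism by Lemma \ref{criterion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{kodaira}, we may choose $\eta_1,\eta_2\in\Lambda$ which are part of a basis of $\Lambda$. For $s\in\C$, let
$$\alpha(s)=(\exp(s\eta_1),\exp(s\eta_2))\in H^1(B,\mathcal S)^2.$$
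We represent $\eta_1$ and $\eta_2$ by cocycles $(\eta_1^{kl})$ and $(\eta_2^{kl})$ on a finite open cover $\{U_k\}$ of $B$, chosen so that each critical value of $\pi$ lies in only one $U_k$. We glue the manifolds $f^{-1}(U_k)\times\C$ by the translations
$$(\exp(s\eta_1^{kl}),\exp(s\eta_2^{kl})),$$
which depend holomorphically on $s$. This gives a complex manifold $\mathcal X$, proper over $B\times\C$, such that $\mathcal X\to\C$ is a submersion with fibres $\mathcal X_s=X_{\alpha(s)}$. All the fibres are diffeomorphic to $\mathcal X_0=X$, so they are simply connected by Lemma \ref{untwisted}.

If $s\in\Q$, then $\alpha(s)\in\Sha^2$, and (1) follows from Lemma \ref{projective}. Since $\alpha(0)=0$, Proposition \ref{count} gives (2).

Let $m\ge3$ and let $\alpha=\alpha(1/m)$. For integers $k,l$, we have $k\alpha_1+l\alpha_2=0$ if and only if $k\eta_1+l\eta_2\in m\Lambda$, that is, if and only if $m$ divides both $k$ and $l$. Hence the stabiliser of $\alpha$ in $\GL(2,\Z)$ is the kernel of reduction modulo $m$, and the orbit of $\alpha$ is identified with the image of $\GL(2,\Z)$ in $\GL(2,\Z/m)$. This image consists of all the matrices of determinant $\pm1$, so it has
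$$2\,|\SL(2,\Z/m)|=2m^3\prod_{p\mid m}\Big(1-\frac1{p^2}\Big)$$
elements. The group $\Gamma$ acts on it by left multiplication. As $m\ge3$ and the matrices in $\Gamma$ have entries in $\{0,\pm1\}$, the action is free. Dividing by $|\Gamma|=12$ and applying Proposition \ref{count}, we obtain (3).
\end{proof}

\begin{remark}\label{higher}
Let $n\ge3$ and $1\le\kappa\le n-2$. Let $V$ be a smooth projective variety of dimension $\kappa-1$ with ample canonical divisor, and let $W$ be an abelian variety of dimension $n-\kappa-2$. The $n$-folds $\mathcal X_{1/m}\times V\times W$ are diffeomorphic and have Kodaira dimension $\kappa$, and
$$\mu(\mathcal X_{1/m}\times V\times W)\ge\mu(\mathcal X_{1/m}).$$
Indeed, an isomorphism $X_\alpha\times V\times W\simeq X_\beta\times V\times W$ induces an automorphism of the canonical model $B\times V$. Since $V$ is not uniruled, this automorphism permutes the curves $B\times\{v\}$. Hence $X_\alpha\times W\simeq X_\beta\times W$, and comparing the fibres of the Albanese maps gives $X_\alpha\simeq X_\beta$.

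The construction gives no information on threefolds of Kodaira dimension zero or two, nor on varieties of general type of higher dimension, for which the corresponding question is asked in \cite{BCT25}.
\end{remark}

\end{document}
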